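\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Effective equidistribution of closed orbits, uniformly in the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a semisimple subgroup of a semisimple Lie group $G$, without compact factors and irreducible on $\fg/\fh$. We prove that closed $H$-orbits $Y$ in $X=\Gamma\backslash G$ equidistribute at a polynomial rate in the ratio $\vol(Y)/\vol(X)$. The lattice $\Gamma$ is arbitrary, the exponent does not depend on it, and the resulting threshold for equidistribution is optimal. Neither arithmeticity nor property $(\tau)$ is used. For totally geodesic hypersurfaces in hyperbolic $n$-manifolds, $n\ge5$, we obtain the exponent $\frac12-\frac1{n-2}$.
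\end{abstract}

\maketitle

\section{Introduction}

By theorems of Ratner and of Mozes and Shah \cite{MS}, large closed orbits of a semisimple group equidistribute unless an intermediate orbit prevents it. Einsiedler, Margulis and Venkatesh \cite{EMV} gave a polynomial rate when the centralizer is finite. A first case with a centralizer was treated by Aka, Einsiedler, Li and Mohammadi \cite{AELM}, and the general case by Wieser \cite{W}. Adelic versions were proved in \cite{EMMV,ELMW}.

These proofs need a spectral gap on the closed orbits that is uniform in the orbit, and they take it from property $(\tau)$ for congruence subgroups. For a non-congruence arithmetic lattice the exponent then depends on the lattice, and non-arithmetic lattices are not covered. Moreover, when the ambient space varies, the orbit has to be larger than a high power of the complexity of that space. Projection theorems give another route to polynomial rates \cite{LM,LMW,Lin,LMY}, in which the exponents are allowed to depend on the quotient. We remove these restrictions for a large class of pairs $(G,H)$.

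Let $G$ be a connected semisimple linear Lie group without compact factors. Let $H=H^+C$ be a connected subgroup, where $H^+$ is semisimple without compact factors and $C$ is compact and commutes with $H^+$. We assume throughout that
\begin{equation}\label{irr}
H^+\text{ acts irreducibly and nontrivially on the real vector space }\fg/\fh .
\end{equation}
Examples are $\SO(p,q)^\circ\subset\SL_{p+q}(\R)$ for $pq\neq0$ and $p+q\ge3$, $\operatorname{Sp}_{2n}(\R)\subset\SL_{2n}(\R)$ for $n\geq2$, the stabilizer of a hyperplane in $\SO(n,1)^\circ$ or $\SU(n,1)$ for $n\ge3$, a noncompact real form of a complex simple group, and the diagonal in the square of a simple group.

Fix Haar measures on $G$ and $H$. For a lattice $\Gamma<G$ put $X=\Gamma\backslash G$, with invariant probability measure $m_X$. If $Y\subset X$ is a nonempty finite union of closed $H$-orbits of finite volume, we let $\mu_Y$ be its normalized volume measure and put
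\[
D(Y)=\vol(Y)/\vol(X).
\]
We write $\lambda(X)\le1$ for the spectral gap of $X$, defined in \S\ref{ss:gap}. It is bounded below in terms of $G$ if $G$ has property (T) or $\Gamma$ is a congruence lattice.

\begin{thm}\label{thm:main}
There exist $\kappa>0$ and $\ell\in\mathbb N$ such that for every lattice $\Gamma<G$, every $Y$ as above and every $f\in C^\infty(X)$,
\[
|\mu_Y(f)-m_X(f)|\ll\lambda(X)^{-1}D(Y)^{-\kappa}\|f\|_{C^\ell}.
\]
The numbers $\kappa,\ell$ and the implied constant depend only on $G$ and $H$.
\end{thm}

In one basic case we can give an explicit exponent, which tends to the square root exponent $1/2$ as the dimension grows.

\begin{thm}\label{thm:hyp}
For $G=\SO(n,1)^\circ$ and $H=\SO(n-1,1)^\circ$ with $n\ge5$, Theorem \ref{thm:main} holds with $\kappa=\frac12-\frac1{n-2}$.
\end{thm}

The ratio $D(Y)$ is the correct parameter. As far as we know, the following criterion has not appeared even for congruence lattices.

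\begin{cor}\label{cor:iff}
Let $Y_i\subset X_i=\Gamma_i\backslash G$ be as above, with $\inf_i\lambda(X_i)>0$. Then $\sup_{\|f\|_{C^\ell}\le1}|\mu_{Y_i}(f)-m_{X_i}(f)|\to0$ if and only if $\vol(Y_i)/\vol(X_i)\to\infty$.
\end{cor}

For congruence lattices, polynomial decay of Hecke operators is deduced in \cite{COU} from bounds towards the Ramanujan conjecture. The next statement needs no automorphic input.

\begin{cor}\label{cor:hecke}
Let $L$ be a connected noncompact simple linear Lie group. There are $\kappa>0$ and $\ell$ such that for every lattice $\Gamma<L$ and every $g$ in its commensurator, the normalized Hecke operator $T_g$ on $X=\Gamma\backslash L$ satisfies
\[
|m_X(f_1\,T_gf_2)-m_X(f_1)m_X(f_2)|\ll_L\lambda(X)^{-1}\Big(\frac{\deg T_g}{\vol X}\Big)^{-\kappa}\|f_1\|_{C^\ell}\|f_2\|_{C^\ell}.
\]
\end{cor}

A non-arithmetic hyperbolic manifold has only finitely many totally geodesic hypersurfaces of finite volume \cite{BFMS,MM}. For such manifolds the content of Theorem \ref{thm:main} is its uniformity, as in the following application.

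\begin{cor}\label{cor:hybrid}
Let $M$ be an orientable hyperbolic $n$-manifold of finite volume, $n\ge3$. Suppose that $M$ contains a totally geodesic hypersurface $\Sigma$ of finite volume, which such hypersurfaces can cross only at right angles. Then the total volume of all finite volume totally geodesic hypersurfaces of $M$ is $\ll_n\vol(M)^{A}$, where $A$ depends only on $n$.
\end{cor}

By the angle rigidity theorem of \cite{FLMS}, this applies to the hybrids of Gromov and Piatetski-Shapiro. For hybrid $3$-manifolds, \cite{LM} bounds the number of surfaces with an exponent that depends on the mixing rate of $M$. For complex submanifolds of ball quotients see \cite{HZ}.

We now describe the proof. Let $\rho_r$ be the density of $Y$ at scale $r$. We estimate its $L^{1+s}$-norm for a small $s>0$. The ratio of these norms at two consecutive scales is an average over $Y$ with weight $\rho_r^s$, and this weight becomes $H$-invariant as $s\to0$. Magnifying $Y$ around a weighted random point therefore produces, in the limit, a random measure on $\fg/\fh$ with $H$-invariant law. We show that this measure is Lebesgue measure, unless the number of sheets of $Y$ in view stays bounded. So the norm grows by an arbitrarily small power of $1/r$ until the sheets become isolated. This is then played against a decay estimate that holds in every unitary representation.

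Several ingredients come from earlier work. The shearing argument in \S\ref{sec:random} is Ratner's \cite{R}, in the form given in \cite{Ein}. Magnification limits are used as in \cite{HS}, and their mass transport property is the one studied in \cite{LT}. Working with $L^p$-norms across scales is in the spirit of \cite{Sh}. The passage from nearly full dimension to equidistribution follows the pattern of \cite{BG,LMW}.

The theorem has two limitations. The general exponent $\kappa$ comes from a compactness argument, and we do not compute it. Also, \eqref{irr} excludes intermediate subgroups, and hence the pair $\SL_k\times\SL_l\subset\SL_{k+l}$ of \cite{AELM}.

\section{Notation and preliminaries}

\subsection{Setup}
Implied constants depend on $G$, $H$ and on parameters chosen in terms of them. They do not depend on $\Gamma$ or $Y$ unless indicated. Write $\fg=\fh\oplus\fr$ with $\fr$ invariant under $H$, and put $d=\dim\fr$ and $h.w=\Ad(h)w$. Fix a Euclidean norm on $\fg$, and let $B(r)$ be the open ball of radius $r$ about $0$ in $\fr$.

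Let $m$ and $\mu$ be the unnormalized volume measures on $X$ and $Y$. Put $V=\mu(Y)$ and $D=D(Y)$. The norms $\|\cdot\|_p$ refer to $m$. We always write $p=1+s\in(1,2]$ and $q=p/s$ for the dual exponent.

The group acts on functions by $gf(x)=f(xg)$, and $\fg$ acts by differentiation. We put $\chi*f=\int\chi(g)\,gf\,dg$. We let $\cS_\ell(f)=\sum\|\cD f\|_2$, summed over monomials $\cD$ of degree at most $\ell$ in a basis of $\fg$. The norm $\|f\|_{C^\ell}$ is defined in the same way with supremum norms.

\subsection{The spectral gap}\label{ss:gap}
Fix a symmetric probability density $\varphi\in C_c^\infty(G)$ with $\varphi(e)>0$, bi-invariant under a maximal compact subgroup. Put $Af=\varphi*f$, and let $1-\lambda(X)$ be the norm of $A$ on the functions of mean zero in $L^2(X)$. For a hyperbolic manifold one has $\lambda(X)\asymp\min(1,\lambda_1)$, where $\lambda_1$ is the bottom of the nonzero spectrum of the Laplacian.

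\subsection{Counting sheets}
For $x\in X$ define
\[
Z_x=\{w\in\fr:xe^w\in Y\},\qquad n_r(x)=\#(Z_x\cap B(r)),\qquad\rho_r=r^{-d}n_r .
\]
Then $Z_{xh}=h^{-1}.Z_x$ for $h\in H$. All radii below are at most a bounded multiple of a sufficiently small constant $r_0=r_0(G,H)$. The following facts come from local coordinates on $G$ and do not involve the injectivity radius of $X$.

The map $(y,w)\mapsto ye^{-w}$ from $Y\times B(r)$ to $X$ has Jacobian $\asymp1$. Hence for Borel $F\geq0$,
\begin{equation}\label{unfold}
\int_X\sum_{w\in Z_x\cap B(r)}F(xe^w)\,dm(x)\asymp r^d\int_YF\,d\mu .
\end{equation}
The map $(y,w)\mapsto(ye^w,-w)$ is an involution of $\{(y,w):y\in Y,\ w\in Z_y\}$. Its Jacobian is $1+O(|w|)$, so for $F\ge0$ supported in $|w|<r$,
\begin{equation}\label{swap}
\int_Y\sum_{w\in Z_y}F(y,w)\,d\mu=(1+O(r))\int_Y\sum_{w\in Z_y}F(ye^w,-w)\,d\mu .
\end{equation}
For small $w,w'$ define $\tau_w(w')\in\fr$ by $e^{w'}H=e^we^{\tau_w(w')}H$. Then $\tau_w(w)=0$, and $\tau_w$ has derivative $I+O(|w|+|w'|)$. Near the origin, $Z_{xe^w}=\tau_w(Z_x)$. In particular, for $|w|<r$ we have $n_r(x)\le n_{3r}(xe^w)$ and $n_r(xe^w)\le n_{3r}(x)$. Let $R\ge1$ and cover $B(Rr)$ by $O(R^d)$ balls of radius $r/4$ with centres $w_j$. This gives
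\begin{equation}\label{cover}
n_{Rr}(x)\le\sum_jn_r(xe^{w_j}),\qquad\sum_{w\in Z_x\cap B(Rr)}\frac1{n_r(xe^w)}\ll R^d .
\end{equation}

\begin{lem}\label{lem:doubling}
Let $R\ge1$ and $Rr\le r_0$. Uniformly in $0<s\le1$,
\[
\|\rho_{Rr}\|_p\ll_R\|\rho_r\|_p,\qquad
\|\rho_r\|_p^p\asymp\int_Y\rho_r^s\,d\mu,\qquad
\int_Y\frac{n_{Rr}^{1+s}}{n_r}\,d\mu\ll_R\int_Yn_r^s\,d\mu .
\]
\end{lem}

\begin{proof}
The first estimate follows from \eqref{cover} and the invariance of $m$. By \eqref{unfold},
\[
\int_Xn_{r/3}^{1+s}\,dm\ll r^d\int_Yn_r^s\,d\mu\ll\int_Xn_{3r}^{1+s}\,dm ,
\]
which gives the second. For the third, use \eqref{unfold} with radius $Rr$ and then \eqref{cover}. The left side is bounded by $O(r^{-d})\int_Xn_{3Rr}^{1+s}\,dm$, and the first two estimates apply.
\end{proof}

\begin{lem}\label{lem:sample}
If $j_0q>\dim G$ and $F\in C^{j_0}(X)$, then
\[
\mu(|F|)\ll\|\rho_r\|_p\sum_{j\le j_0}r^j\|\nabla^jF\|_q .
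\]
\end{lem}

\begin{proof}
Let $\Phi(x)=\sup_{|w|<r}|F(xe^w)|$. By \eqref{unfold}, $\mu(|F|)\ll\int\rho_r\Phi\,dm$. Apply the Sobolev inequality to $g\mapsto F(xg)$ on a ball of radius $O(r)$ in $G$, and integrate over $x$. This gives $\|\Phi\|_q\ll\sum_jr^j\|\nabla^jF\|_q$. Now use H\"older's inequality.
\end{proof}

Put $\Theta=\|\rho_{r_0}\|_p$, and define $\psi$ by $\mu(\varphi*f)=\int\psi f\,dm$. Explicitly,
\[
\psi(\Gamma g)=\int_Y\sum_{\gamma\in\Gamma}\varphi(g'^{-1}\gamma g)\,d\mu(\Gamma g').
\]
We have $\rho_{r_0}\ll\psi$, and $\psi$ is dominated by a sum of $O(1)$ translates of $\rho_{r_0}$. Thus $\|\psi\|_p\asymp\Theta$.

\begin{lem}\label{lem:finite}
There is $s_0=s_0(G,H)>0$ such that $\Theta<\infty$ whenever $s\le s_0$.
\end{lem}

\begin{proof}
Let $|g|=\max(\|g\|,\|g^{-1}\|)$. The number of terms in the sum defining $\psi(\Gamma g)$ is $\ll_\Gamma|g|^{c}$ with $c=c(G)$. So on an orbit $y_0H\subset Y$ we have $\rho_{r_0}(y_0h)\ll_{\Gamma,Y}|h|^c$. By reduction theory \cite{Bo,GR} and Margulis' arithmeticity theorem, the orbit is covered by finitely many Siegel sets. In these, the Haar density in the split torus variable $a$ is $\ll_Y|a|^{-c'}$ with $c'=c'(H)>0$. Thus $\int_Y\rho_{r_0}^s\,d\mu<\infty$ for $s<c'/c$, and Lemma \ref{lem:doubling} applies.
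\end{proof}

\section{Invariant random measures}\label{sec:random}

Fix a continuous function $\phi$ on $\fr$ with $1_{B(1)}\le\phi\le1_{B(2)}$. Let $\cM$ be the space of Radon measures $\xi$ on $\fr$ with $\xi(\phi)=1$, with the vague topology. Let $\cM_0=\{\xi\in\cM:0\in\supp\xi\}$. Both spaces are Polish. We identify $\xi$ with its positive multiples, so that $H$ acts continuously on $\cM_0$. Put $\xi^w(E)=\xi(E+w)$, and let $T_w\xi$ be the class of $\xi^w$. Then $hT_w=T_{h.w}h$. The map $(w,\xi)\mapsto T_w\xi\in\cM$ is continuous at $(w,\xi)$ if $\xi\in\cM_0$ and $|w|<1$, and also if $w\in\supp\xi$.

A probability measure $P$ on $\cM_0$ is \emph{unimodular} if
\begin{equation}\label{mtp}
\E\int F(\xi,w)\,d\xi(w)=\E\int F(\xi^w,-w)\,d\xi(w)
\end{equation}
for every Borel $F\geq0$ that is homogeneous of degree $-1$ in $\xi$.

\begin{prop}\label{prop:rigid}
Let $P$ be unimodular and $H^+$-invariant, and assume that $\xi(\{0\})=0$ almost surely. Then $\xi$ is almost surely a multiple of Lebesgue measure.
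\end{prop}

\begin{proof}
Let $U=\{u_t\}$ be a one-parameter unipotent subgroup of $H^+$ that projects nontrivially to each simple factor. Its fixed space $\fr^U$ is a proper subspace of $\fr$. Let $\xi\mapsto P_\xi$ be the ergodic decomposition of $P$ for $U$. By Moore's theorem, $U$-invariant functions in $L^2(P)$ are $H^+$-invariant. So almost every $P_\xi$ is $H^+$-invariant.

\emph{Step 1: nearby generic points.}
For $w\ne0$ the set $\{h\in H^+:h^{-1}.w\in\fr^U\}$ is a proper analytic subset, by \eqref{irr}, and so it is null. By Fubini's theorem and the invariance of $P$, we get $\xi(\fr^U\setminus\{0\})=0$ almost surely. Hence $\xi(\fr^U)=0$ almost surely.

By the theorems of Birkhoff, Egorov and Lusin, there is a compact set $\cK\subset\cM_0$, of measure as close to $1$ as we like, with two properties. The map $\xi\mapsto P_\xi$ is continuous on $\cK$. The averages $\frac1T\int_0^T\delta_{u_t\xi}\,dt$ converge weakly to $P_\xi$, uniformly on $\cK$.

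Let $\mathcal N$ be the set of $\xi\in\cK$ for which $\{w:T_w\xi\in\cK\}$ does not have $\xi$-density one at $0$. By the Besicovitch density theorem, $\xi\{w:T_w\xi\in\mathcal N\}=0$ for every $\xi$. Applying \eqref{mtp} to $F=1_{\mathcal N}(\xi)1_{B(1)}(w)/\xi(B(1))$ gives $P(\mathcal N)=0$. So for almost every $\xi\in\cK$ there are $w_k\to0$ with $w_k\notin\fr^U$ and $\xi_k:=T_{w_k}\xi\in\cK$. Note that $\xi_k\to\xi$.

\emph{Step 2: shearing.}
The polynomial $t\mapsto u_t.w_k$ is nonconstant. So there are $t_k\to\infty$ with $\max_{0\le t\le t_k}|u_t.w_k|=1/2$. Along a subsequence, $u_{\sigma t_k}.w_k$ converges uniformly in $\sigma\in[0,1]$ to a nonzero polynomial $v(\sigma)$.

Let $\sigma$ be uniformly distributed in $[0,1]$. By the choice of $\cK$, the laws of $(\sigma,u_{\sigma t_k}\xi)$ and of $(\sigma,u_{\sigma t_k}\xi_k)$ both converge to $\mathrm{Leb}\otimes P_\xi$. On the other hand
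\[
u_{\sigma t_k}\xi_k=T_{u_{\sigma t_k}.w_k}\,u_{\sigma t_k}\xi .
\]
By the continuous mapping theorem, $T_{v(\sigma)}$ preserves $P_\xi$ for almost every $\sigma$.

The vectors $v$ for which $T_v$ preserves $P_\xi$ thus form a nonzero $H^+$-invariant subgroup of $\fr$. The tangent spaces of a nonzero $H^+$-orbit span $\fr$, by \eqref{irr}. So this subgroup contains an open set, and it equals $\fr$. Since $P(\cK)$ was arbitrarily close to $1$, the measure $P$ is invariant under every $T_v$.

\emph{Step 3: conclusion.}
Consider Borel functions $F(\xi;w_0,w_1,w_2)\ge0$ that are homogeneous of degree $-1$ in $\xi$ and satisfy $F(\xi^v;w_0-v,w_1-v,w_2-v)=F(\xi;w_0,w_1,w_2)$. Put
\[
I(F)=\E\iint F(\xi;0,w,z)\,d\xi(w)\,dz .
\]
By \eqref{mtp}, $I(F)$ is unchanged when the variables $w_0,w_1$ of $F$ are exchanged. By the invariance of $P$ under $T_{-z}$, it is unchanged when $w_0,w_2$ are exchanged. So it is also unchanged when $w_1,w_2$ are exchanged. Since $F(\xi;0,w,z)$ is an arbitrary Borel function on $\cM_0\times\fr^2$, we obtain $\xi\otimes\mathrm{Leb}=\mathrm{Leb}\otimes\xi$ almost surely. This proves the proposition.
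\end{proof}

\section{Growth of the density across scales}\label{sec:growth}

Put $J(r)=\int_Y\rho_r^s\,d\mu$. It is finite for $s\le s_0$, by Lemmas \ref{lem:doubling} and \ref{lem:finite}.

\begin{prop}\label{prop:step}
For every $\varepsilon>0$ the following holds for all sufficiently small $s>0$. For all $\Gamma$ and $Y$ and all $r\le s$,
\[
J(r/2)\le(1+\varepsilon s)J(r)\qquad\text{or}\qquad J(r)\le s^{-1}r^{-ds}V .
\]
\end{prop}

\begin{proof}
Suppose that both inequalities fail along a sequence $(\Gamma_i,Y_i,s_i,r_i)$ with $r_i\le s_i\to0$. We mostly omit the index $i$. Let $\E_i$ denote expectation for the probability measure on $Y$ proportional to $n_r^s\,\mu$. Since $\int n_r^s\,d\mu>V/s$, the event $\{n_r\le T\}$ has probability at most $sT^s$. Hence
\begin{equation}\label{many}
n_r\to\infty\quad\text{in probability.}
\end{equation}
By Lemma \ref{lem:doubling}, for each $R\geq2$ and all large $i$,
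\begin{equation}\label{tight}
\E_i(n_{Rr}/n_r)\ll_R1,\qquad\E_i(n_{2r}/n_{r/R})\ll_R1 .
\end{equation}
In particular
\begin{equation}\label{weight}
\E_i\big|(n_{Rr}/n_r)^{s}-1\big|\to0 .
\end{equation}
For $y\in Y$ let $\xi_y\in\cM$ be the normalization of $\sum\delta_{w/r}$, summed over $w\in Z_y\cap B(r_0)$. By the first bound in \eqref{tight}, the laws of $\xi_y$ are tight. Pass to a subsequence along which they converge to a law $P$. By the second bound, $P$ is carried by $\cM_0$. We verify the hypotheses of Proposition \ref{prop:rigid}.

\emph{Invariance.}
Let $h\in H$. On any compact set, $\xi_{yh^{-1}}$ and $h\xi_y$ agree for large $i$. Also $n_r(yh)\le n_{Rr}(y)$ for some $R=R(h)$. For bounded continuous $f\ge0$, the invariance of $\mu$ therefore gives
\[
\E_if(\xi_{yh^{-1}})\le\E_i\big[(n_{Rr}/n_r)^sf(\xi_y)\big].
\]
By \eqref{weight} we get $h_*P\le P$, and so $h_*P=P$.

\emph{Unimodularity.}
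Fix $R\geq2$. For $|w|<R$ put
\[
\Delta(\xi,w)=\int\phi\Big(\frac{z-w/2}{2R}\Big)\,d\xi(z).
\]
Then $\Delta(\xi,w)\geq\xi(B(R))$ and $\Delta(\xi^w,-w)=\Delta(\xi,w)$. Let $\Lambda$ be the finite measure $\Delta(\xi,w)^{-1}d\xi(w)\,dP(\xi)$ on $\cM_0\times B(R)$. For functions supported in $|w|<R$, the identity \eqref{mtp} says that $\Lambda$ is invariant under the involution $\iota(\xi,w)=(T_w\xi,-w)$.

Let $f\geq0$ be bounded and continuous on $\cM\times\fr$, and zero for $|w|\ge R$. Then $\Lambda(f)$ is the limit of
\[
\E_i\int\frac{f(\xi_y,w)}{\Delta(\xi_y,w)}\,d\xi_y(w).
\]
Apply \eqref{swap} to this expression. The weight $n_r(y)^s$ becomes $n_r(ye^{rw})^s$, which is at most $n_{3Rr}(y)^s$. The measure $\xi_y$ becomes $\xi_{ye^{rw}}$, the normalized image of $\xi_y$ under $z\mapsto r^{-1}\tau_{rw}(rz)$. These maps converge to $z\mapsto z-w$, locally uniformly in $z$ and $w$. After the substitution, the integrand is at most $\|f\|_\infty(n_{3Rr}/n_r)^s$. So \eqref{weight} and the continuous mapping theorem give $\Lambda(f)\le\Lambda(f\circ\iota)$. The measures $\Lambda$ and $\iota_*\Lambda$ have the same mass, so they are equal.

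\emph{No atom at the origin.}
Let $\hat\fr=\{(l,w)\in\mathbb P(\fr)\times\fr:w\in l\}$. The projection $\hat\fr\to\fr$ is proper, $H$-equivariant, and bijective over $\fr\setminus\{0\}$. Let $\hat\xi_y$ be the lift to $\hat\fr$ of the restriction of $\xi_y$ to $\fr\setminus\{0\}$. Along a further subsequence, $(\xi_y,\hat\xi_y)$ converges in law to a pair $(\xi,\hat\xi)$. Its law, modulo a common scalar, is $H$-invariant by the argument given above.

We have $\xi_y(\{0\})\le1/n_r(y)$. So by \eqref{many}, $\hat\xi$ projects onto $\xi$. On the invariant event $\xi(\{0\})>0$, restrict $\hat\xi$ to the fibre $\mathbb P(\fr)$ over $0$ and normalize it. If this event had positive probability, averaging would give an $H$-invariant probability measure on $\mathbb P(\fr)$. By Poincar\'e recurrence, such a measure is supported on lines fixed by every one-parameter unipotent subgroup, and hence by $H^+$. This contradicts \eqref{irr}.

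Proposition \ref{prop:rigid} now shows that $P$ is concentrated on Lebesgue measure. Therefore $Q=2^dn_{r/2}/n_r$ tends to $1$ in probability. Since $0<Q\le2^d$, we have $\E_iQ\to1$. By concavity,
\[
J(r/2)/J(r)=\E_iQ^s\le1+s(\E_iQ-1)=1+o(s).
\]
This is a contradiction.
\end{proof}

\begin{cor}\label{cor:dim}
For $0<\varepsilon\le1/2$ and all sufficiently small $s>0$, we have
\[
\|\rho_r\|_p\ll_s r^{-2\varepsilon/q}\,\Theta+r^{-d/q}V^{1/p}\qquad(0<r\le r_0).
\]
\end{cor}

\begin{proof}
For $r\le s$ we have $J(r/2)\le(1+\varepsilon s)J(r)$ or $J(r/2)\le s^{-1}(r/2)^{-ds}V$, because $J(r/2)\le2^{ds}J(r)$. Moreover $1+\varepsilon s\le2^{2\varepsilon s}\le2^{ds}$. Induction over dyadic scales and Lemma \ref{lem:doubling} give $J(r)\ll_sr^{-2\varepsilon s}\Theta^p+r^{-ds}V$. Take $p$-th roots and use $s/p=1/q$.
\end{proof}

\section{From density bounds to almost invariance}

Let $a,b>0$. We say that $\mu$ is \emph{almost invariant with parameters $(p,a,b)$} if the following holds for some $\ell$. For every compact $\mathcal C\subset G$, every $\chi\in C^\ell(G)$ supported in $\mathcal C$, every bounded $f$, every unit vector $z\in\fg$ and every $r\le r_0$,
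\begin{equation}\label{AI}
|\mu(z(\chi*f))|\ll_{\mathcal C}\big(r^a\Theta+r^{-b}V^{1/p}\big)\|\chi\|_{C^\ell}\|f\|_q .
\end{equation}
Here $\ell$ and the constants must be independent of $\Gamma$ and $Y$. It suffices to check \eqref{AI} for one nonzero $z=v\in\fr$. Indeed, the left side vanishes for $z\in\fh$. Replacing $v$ by $h.v$ amounts to translating $\chi$, and finitely many of the vectors $h.v$ span $\fr$.

\begin{prop}\label{prop:AI}
There are $p\le1+s_0$ and $a,b>0$, depending only on $G$ and $H$, such that $\mu$ is almost invariant with parameters $(p,a,b)$.
\end{prop}

\begin{proof}
Let $U=\{u_t\}$ be as in \S\ref{sec:random}. Since $U$ is unipotent and nontrivial on $\fr$, there are $w,v\in\fr$ with $v\neq0$ and $u_t.w=w+tv$. Then $U$ fixes $v$, and as operators $t\,u_tv=u_tw-wu_t$. Hence for $g\in C^2(X)$,
\[
t\langle u_tvg,vg\rangle=\langle u_twg,vg\rangle+\langle u_tg,wvg\rangle .
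\]
It follows that $|\langle u_tvg,vg\rangle|\ll(1+|t|)^{-1}\cS_2(g)^2$. No spectral gap is involved here.

Assume that $\|\chi\|_{C^2}=1$. For $L\ge1$ put
\[
F=\frac1L\int_0^Lu_t\,v(\chi*f)\,dt .
\]
Then $\mu(F)=\mu(v(\chi*f))$. The linear map $f\mapsto F$ has norm $\ll L^{-1/3}$ on $L^2$ and $\ll1$ on $L^\infty$. By interpolation, $\|F\|_q\ll L^{-2/(3q)}\|f\|_q$. With $N=\dim G$ we have $\|\Ad u_t\|\ll(1+|t|)^N$, so $\|\nabla F\|_q\ll L^N\|f\|_q$.

Put $\beta=2/(3N+3)$ and $\varepsilon=\beta/4$. Choose $s\le s_0$ so small that Corollary \ref{cor:dim} holds and $q>N$. Given $r$, take $L=r^{-1/(N+1)}$. Lemma \ref{lem:sample} with $j_0=1$ gives
\[
|\mu(v(\chi*f))|\ll r^{\beta/q}\|\rho_r\|_p\|f\|_q\ll\big(r^{\beta/(2q)}\Theta+r^{-d/q}V^{1/p}\big)\|f\|_q .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The theorem follows from Lemma \ref{lem:finite}, Proposition \ref{prop:AI} and the next statement.

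\begin{prop}\label{prop:final}
Suppose that $\Theta<\infty$ and that $\mu$ is almost invariant with parameters $(p,a,b)$. Then the estimate of Theorem \ref{thm:main} holds with $\kappa=\frac{a}{q(a+b)}$.
\end{prop}

\begin{proof}
Write $\lambda=\lambda(X)$. We may assume that $\lambda^{-1}D^{-\kappa}$ is smaller than a suitable constant, since otherwise the estimate is trivial. Take $r=D^{-1/(q(a+b))}$, which is then at most $r_0$. The factor in \eqref{AI} becomes
\[
E:=r^a\Theta+r^{-b}V^{1/p}=D^{-\kappa}\big(\Theta+D\,m(X)^{1/p}\big).
\]
Each element of $\supp\varphi$ is a product of boundedly many exponentials of bounded vectors. So \eqref{AI} gives
\[
|\mu((1-A)(\chi*f))|\ll E\|\chi\|_{C^\ell}\|f\|_q .
\]
If $f$ has mean zero, interpolation between $L^2$ and $L^\infty$ gives $\|A^jf\|_q\le2(1-\lambda)^{2j/q}\|f\|_q$. For such $f$ we have $\mu(A^j(\chi*f))\to0$, because $\psi\in L^p$. Therefore
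\[
\mu(\chi*f)=\sum_{j\ge0}\mu\big((1-A)A^j(\chi*f)\big).
\]
For $j\geq1$ we write $A^j(\chi*f)=\varphi*A^{j-1}(\chi*f)$ and sum the geometric series. After subtracting the mean, we obtain for every bounded $f$
\begin{equation}\label{last}
|\mu(\chi*f)-D\,m(\chi*f)|\ll\lambda^{-1}E\|\chi\|_{C^\ell}\|f\|_q .
\end{equation}
Taking $\chi=\varphi$ gives $\|\psi-D\|_p\ll\lambda^{-1}E$. Hence
\[
\Theta\ll D\,m(X)^{1/p}+\lambda^{-1}D^{-\kappa}\Theta .
\]
Since $\Theta$ is finite, the last term can be absorbed. Thus $E\ll D^{1-\kappa}m(X)^{1/p}$.

Finally, a local parametrix for a high power of an invariant elliptic operator on $G$ gives an identity $f=\chi_1*\cD f+\chi_2*f$. Here $\chi_1,\chi_2\in C_c^\ell(G)$ and the differential operator $\cD$ depend only on $G$ and $\ell$. Apply \eqref{last} to both terms, use $\|\cdot\|_q\le m(X)^{1/q}\|\cdot\|_\infty$, and divide by $V=D\,m(X)$.
\end{proof}

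\section{Proof of Theorem \ref{thm:hyp}}

Now $G=\SO(n,1)^\circ$, $H=\SO(n-1,1)^\circ$ and $d=n$. We take $p=q=2$, and prove that $\mu$ is almost invariant with $a=(n-4)/2$ and $b=1$. Proposition \ref{prop:final} then gives $\kappa=\frac{n-4}{2(n-2)}$, as required.

We first check that $\Theta<\infty$. Since $Y$ has finitely many cusps, the hyperplanes of $Y$ that reach high into a cusp of $X$ are vertical in the upper half-space model. They form finitely many periodic parallel families. So $n_{r_0}\ll_Yy$ at height $y$, and $\int_1^\infty y^2\,y^{-n}\,dy<\infty$.

Write $\fr=\R v\oplus\R^{n-2}\oplus\R v^-$, where $v$ and $v^-$ are null vectors. Let $\{a_t\}\subset H$ act on the three summands by $e^t,1,e^{-t}$. Let $\{u_x:x\in\R^{n-2}\}\subset H$ be its expanding horospherical subgroup. Thus $u_x.v=v$, and $u_x.y=y+\langle x,y\rangle v$ for $y\in\R^{n-2}$, and $a_tu_xa_{-t}=u_{e^tx}$. The elements $u_xe^{\tau v}$ form the expanding horospherical subgroup $N$ of $G$, which is abelian. We choose the norm invariant under $\SO(n-1)\subset H$, with the three summands orthogonal.

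The following lemma replaces Corollary \ref{cor:dim}. It is a variant of the Margulis function estimates of \cite{MO,LM}.

\begin{lem}\label{lem:pairs}
For $r\le r_0$ we have $\|\rho_r\|_2^2\ll r^{-2}\Theta^2+r^{-n}V$.
\end{lem}

\begin{proof}
The measure $\theta(E)=\int_Y\#(Z_y\cap E)\,d\mu$ on $\fr$ is $H$-invariant, and $\theta(\{0\})=V$. By Lemma \ref{lem:doubling}, $\|\rho_r\|_2^2\asymp r^{-n}\theta(B(r))$. So it suffices to prove that $\theta(B(r)\setminus\{0\})\ll r^{n-2}\theta(B(r_0))$.

Let $e^t=r_0/r$ and $h=ka_tk'$, with $k,k'$ independent and uniform in $\SO(n-1)$. By compactness there is $c>0$ such that, for each $w\neq0$, the $v$-coordinate of $k'.w$ has size at least $c|w|$ with probability at least $1/2$. In that case $ce^t|w|\le|h.w|\le e^t|w|$.

On the other hand, let $w'\ne0$ and suppose that $|h^{-1}.w'|\le c^{-1}e^{-t}|w'|$. Then $k^{-1}.w'$ makes an angle $O(e^{-t})$ with the line $\R v$. This confines the spacelike direction of $k^{-1}.w'$ to two caps of radius $O(e^{-t})$ in $S^{n-2}$, an event of probability $O(e^{-(n-2)t})$. Substituting $w'=h.w$ and averaging over $h$, we obtain
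\[
\tfrac12\,\theta(B(r)\setminus\{0\})\ll e^{-(n-2)t}\,\theta(B(r_0)).\qedhere
\]
\end{proof}

Fix $r\le r_0$ and put $E=r^{(n-4)/2}\Theta+r^{-1}V^{1/2}$. In the rest of this section, functions are smooth with bounded derivatives.

\begin{lem}\label{lem:high}
There are $k,\ell$, depending only on $n$, such that $|\mu(v^kg)|\ll E\,\cS_\ell(g)$.
\end{lem}

\begin{proof}
Since $(\operatorname{ad}v)^3=0$, for $z\in\fg$ and $j\ge2$ we have
\begin{equation}\label{comm}
zv^j=v^{j-2}\cD,
\end{equation}
where $\cD$ has order at most $3$ and is linear in $z$. For $|x|\ge1$ put $y=x/|x|^2\in\fr$. Then $v=u_x.y-y$, so
\[
\langle u_xv^jg,g'\rangle=\langle u_x\,yv^{j-1}g,g'\rangle+\langle u_xv^{j-1}g,yg'\rangle .
\]
As $|y|=1/|x|$, \eqref{comm} shows that three factors $v$ gain one factor $1/|x|$. By induction, $\langle u_xv^{3n}g,g'\rangle$ is bounded by $(1+|x|)^{-n}$ times Sobolev norms of $g$ and $g'$. This bound is integrable over $\R^{n-2}$. Since $u_xa_{-t}=a_{-t}u_{e^tx}$, for any bounded $\omega$ supported in the unit ball and $t\geq0$ we get
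\begin{equation}\label{avg}
\Big\|\int\omega(x)\,u_xa_{-t}v^{3n}g\,dx\Big\|_2\ll e^{-(n-2)t/2}\|\omega\|_\infty\cS_{\ell'}(g)
\end{equation}
for some $\ell'=\ell'(n)$.

Take $k=3n+2\dim G$ and $e^{-t}=r$. Let $F=\int\omega(x)u_xa_{-t}v^kg\,dx$, where $\omega$ is a fixed smooth probability density on the unit ball. Then $\mu(F)=\mu(v^kg)$. Moving a derivative past $u_xa_{-t}$ costs a factor $O(e^t)$ and multiplies $\omega$ by polynomials. So by \eqref{comm} and \eqref{avg},
\[
r^j\|\nabla^jF\|_2\ll r^{(n-2)/2}\cS_\ell(g)\qquad(j\le\dim G).
\]
Now apply Lemmas \ref{lem:sample} and \ref{lem:pairs}.
\end{proof}

It remains to replace $v^k$ by $v$. Choose $\eta\in C_c^\infty(\R)$ with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Put $A_jf=\int\eta(\tau)\,e^{2^j\tau v}f\,d\tau$. Then $\|vA_jf\|_\infty\ll2^{-j}\|f\|_\infty$, and so
\begin{equation}\label{tele}
\mu(vf)=\mu(v(1-A_0)f)+\sum_{j\ge0}\mu(v(A_j-A_{j+1})f).
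\end{equation}
By the moment conditions,
\[
1-A_0=v^k\int c_0(\tau)e^{\tau v}\,d\tau,\qquad v(A_0-A_1)=v^k\int c_1(\tau)e^{\tau v}\,d\tau,
\]
where $c_0$ is bounded with compact support and $c_1\in C_c^\infty(\R)$. By Lemma \ref{lem:high}, the first term of \eqref{tele} is $\ll E\,\cS_{\ell+1}(f)$.

For the other terms put $\alpha=a_{j\log2}$. Then $v(A_j-A_{j+1})=2^{-j}\alpha\,v(A_0-A_1)\alpha^{-1}$. Since $\mu$ is invariant under $\alpha$ and under every $u_x$, the $j$-th term equals $2^{-j}\mu(v^kg_j)$, where
\[
g_j=\iint\omega(x)c_1(\tau)\,u_xe^{\tau v}\alpha^{-1}f\,dx\,d\tau .
\]
We claim that $\cS_\ell(g_j)\ll\cS_\ell(f)$, uniformly in $j$. Move a differential operator past $u_xe^{\tau v}$, and order each resulting monomial with its $\operatorname{Lie}(N)$-factors on the left. These factors are absorbed by $\omega c_1$ on integrating by parts. The remaining factors lie in the opposite parabolic subalgebra, which $\Ad\alpha$ does not expand, so they pass through $\alpha^{-1}$ at no cost. This proves the claim.

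Summing over $j$ gives $|\mu(vf)|\ll E\,\cS_{\ell+1}(f)$. As $\cS_{\ell+1}(\chi*f)\ll\|\chi\|_{C^{\ell+1}}\|f\|_2$, this implies \eqref{AI}, and the theorem follows.\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
One implication is Theorem \ref{thm:main}. For the other, \eqref{unfold} shows that the $r$-neighbourhood of $Y$ has $m_X$-measure $\ll r^dD$. Take $r$ to be a small multiple of $\min(1,D^{-1/d})$. Smoothing the indicator function of this neighbourhood gives $f$ with $f=1$ on $Y$, $m_X(f)\le1/2$ and $\|f\|_{C^\ell}\ll r^{-\ell}$. So the supremum in the corollary is $\gg\min(1,D^{-\ell/d})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hecke}]
Apply Theorem \ref{thm:main} to the diagonal subgroup of $L\times L$, the orbit $Y=\{(\Gamma h,\Gamma gh):h\in L\}$ and the function $f_1\otimes f_2$. We have $D(Y)=\deg T_g/\vol X$. With the kernel $\varphi\otimes\varphi$, we also have $\lambda(X\times X)=\lambda(X)$.
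\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hybrid}]
Let $X$ be the oriented frame bundle of $M$, and let $Y$ correspond to any finite collection of hypersurfaces. The fundamental group of $\Sigma$ is not virtually abelian, so $\Sigma$ meets the thick part of $M$. At such a point choose a frame whose hyperplane meets $\Sigma$ at angle $\pi/4$. Let $f$ be a bump function on a ball around this frame, of small radius depending only on $n$. By hypothesis $\mu_Y(f)=0$, while $m_X(f)\gg1/\vol(M)$. Theorem \ref{thm:main} gives $D(Y)^\kappa\ll\vol(M)/\lambda(X)$. Finally, $\lambda(X)\gg_n\vol(M)^{-2}$ for $n\ge3$ by \cite{Sc,DR}. So we may take $A=1+3/\kappa$.
\end{proof}

\end{document}
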